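\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\car}{\mathbf{1}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Ltwo}{\mathrm{L}^2}
\newcommand{\sing}{\mathrm{s}}
\DeclareMathOperator{\Sys}{Sys}
\DeclareMathOperator{\Erg}{Erg}
\DeclareMathOperator{\Mix}{Mix}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{On the isomorphism problem beyond discrete spectrum}
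\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how hard it is to decide whether two measure-preserving systems are isomorphic. In the first part we show that isomorphism of totally ergodic systems with quasi-discrete spectrum is complete analytic, hence not Borel, in spite of Abramov's complete invariant. This happens already among the factors of a single system of order two, one step beyond the Halmos--von Neumann theorem. The result strengthens the theorem of Foreman, Rudolph and Weiss, and its proof is short and algebraic.

In the second part we prove that isomorphism of actions of any countable amenable group is Borel reducible to isomorphism of free mixing actions of any countably infinite group. Thus the isomorphism problem has the same complexity for all countably infinite amenable groups, and neither ergodicity nor mixing makes it easier. For every countably infinite group it is complete analytic and strictly harder than isomorphism of countable graphs.
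\end{abstract}

\maketitle

\section{Introduction}

The isomorphism problem of ergodic theory, which goes back to von Neumann, asks for a method to tell whether two measure-preserving systems are the same. Its model solution is the theorem of Halmos and von Neumann \cite{HvN}: an ergodic system with discrete spectrum is determined by its group of eigenvalues. Abramov \cite{Abr} extended this to totally ergodic systems with \emph{quasi-discrete spectrum} (``QDS-systems''), and Hahn and Parry \cite{HP} treated their topological counterparts. Haase and Moriakov \cite{HM} organized the theory around an algebraic invariant, the \emph{signature}, and used it to describe all factors of a QDS-system.

For general ergodic transformations there is no such theory. Hjorth \cite{Hj} showed that countable structures cannot serve as complete invariants, and Foreman and Weiss \cite{FW} strengthened this and extended it to amenable groups. Foreman, Rudolph and Weiss \cite{FRW} then proved that the set of isomorphic pairs of ergodic transformations is \emph{complete analytic}, and in particular not Borel. Their intricate symbolic construction has since been adapted to other classes, for instance by Gerber and Kunde \cite{GK} to mixing transformations. For actions of non-amenable groups, isomorphism was shown to be non-Borel by Gardella and Lupini \cite{GL}, following Epstein and T\"ornquist \cite{ET}. Those proofs use rigidity phenomena that amenable groups lack.

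Two questions suggest themselves. How close to discrete spectrum does the difficulty begin? And how does it depend on the acting group?

\medskip

In the first part (Section \ref{s.qds}) we show that it begins immediately. \emph{There is a QDS-system of order two among whose factors isomorphism is complete analytic} (Theorem \ref{t.qds}). The same holds for topological conjugacy and for the relation of being isomorphic to a factor. Since order one means discrete spectrum, the order cannot be lowered. So the phenomenon found in \cite{FRW} occurs inside a class that has had a complete invariant since 1962, and the examples are two-step unipotent affine maps of compact Abelian groups.

\medskip

In the second part (Sections \ref{s.inf} and \ref{s.transfer}) we prove our main result, Theorem \ref{t.transfer}:
\begin{quote}
\emph{If $G$ is a countable amenable group and $\Gamma$ is any countably infinite group, then isomorphism of measure-preserving $G$-systems is Borel reducible to isomorphism of free mixing $\Gamma$-systems.}
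\end{quote}
It has the following consequences.
\begin{enumerate}[a)]
\item The isomorphism problems of all countably infinite amenable groups are Borel bireducible with each other, whether one admits all systems, the ergodic ones, or only the free mixing ones.
\item For every countably infinite group, isomorphism of free mixing systems is complete analytic.
\item For every countably infinite group, this relation lies strictly above isomorphism of countable graphs.
\end{enumerate}
To our knowledge, a) is new even as a reduction of ergodic $\Z^2$-systems to ergodic $\Z$-systems, or of ergodic transformations to mixing ones, and b) was open for general amenable groups. For ergodic transformations, the reduction in c) has been announced by Foreman and Weiss, see \cite{For}.

The proof inserts the given $G$-system as a fibre into a $\Gamma$-system with infinite measure, and then passes to the Poisson suspension. Several ingredients have precursors. The infinite system is a variant of the $(C,F)$-construction \cite{Dan}. That spectral disjointness of the first chaos from the higher ones makes a Poisson suspension remember its base is an idea of Roy \cite{Roy}. Transformations with singular spectrum and dissipative Cartesian powers were studied by Ryzhikov \cite{Ryz}, and proving singularity through small $\mathrm{L}^1$-norms goes back to Bourgain \cite{Bou}. Our main tasks are to obtain these effects for an arbitrary group, where Fourier analysis is not available, and to arrange that the fibre can be recovered from the return times.

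\bigskip

\noindent
{\bf Terminology and Notation.}
Acting groups are countable. A {\bf $\Gamma$-system} $\bfX=(X,\mu)$ is a standard Borel $\Gamma$-space with an invariant probability measure. If the invariant measure is only nonzero and $\sigma$-finite, we speak of a {\bf $\sigma$-finite system}. An isomorphism is an equivariant measure-preserving Borel bijection between invariant conull sets. The Koopman representation is $\pi(\gamma)f=f\circ\gamma^{-1}$. A system is {\bf free} if almost all stabilizers are trivial, and {\bf mixing} if the matrix coefficients of $\pi$ on the orthogonal complement of the constants vanish at infinity. We write $\T$ for the unit circle, $C_4\le\T$ for the group of fourth roots of unity, and $H^*$ for the dual of a discrete Abelian group $H$.

\section{Algebraic, Descriptive and Probabilistic Preliminaries}

\subsection{Signatures}

A {\bf signature} is a triple $(H,\Lambda,\iota)$ consisting of an Abelian group $H$, written additively, an endomorphism $\Lambda$ with $H=\bigcup_n\ker\Lambda^n$, and a monomorphism $\iota:\ker\Lambda\to\T$. Its {\bf order} is the least $n$ with $\Lambda^n=0$. A {\bf morphism} to $(H',\Lambda',\iota')$ is a homomorphism $\alpha:H\to H'$ with $\Lambda'\alpha=\alpha\Lambda$, and with $\iota'\alpha=\iota$ on $\ker\Lambda$. Morphisms are always injective \cite[Section 2.1]{HM}.

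Let $H$ be countable and torsion-free, and let $\eta\in H^*$ extend $\iota$. The homeomorphism $\chi\mapsto\eta\cdot\chi\cdot(\chi\circ\Lambda)$ of $H^*$ preserves Haar measure, and we denote the resulting $\Z$-system by $\bfX_H$. We need the following facts \cite[Cor.~3.5, Thm.~3.6, Cor.~4.2, Thms.~4.4 and 5.6]{HM}.

\begin{thm}[Abramov, Hahn--Parry, Haase--Moriakov]\label{t.abramov}
Let $H$ and $H'$ be countable torsion-free signatures.
\begin{enumerate}[\upshape a)]
\item $\bfX_H$ is a QDS-system with signature $H$, and the underlying homeomorphism is totally minimal.
\item $\bfX_H$ and $\bfX_{H'}$ are isomorphic if and only if they are topologically conjugate, if and only if the signatures are isomorphic.
\item The factors of $\bfX_H$ are precisely the systems $\bfX_L$, where $L\le H$ is $\Lambda$-invariant and the factor map is restriction of characters.
\end{enumerate}
In particular, $\bfX_H$ is isomorphic to a factor of $\bfX_{H'}$ if and only if there is a morphism $H\to H'$.
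\end{thm}

\subsection{Spaces of systems}\label{ss.spaces}

For descriptive set theory we refer to \cite{Kec}. An analytic subset of a standard Borel space is {\bf complete analytic} if every analytic set is its preimage under some Borel map. Such a set is not Borel. An equivalence relation $R$ is {\bf Borel reducible} to an equivalence relation $S$ if there is a Borel map $F$ with $xRy\Leftrightarrow F(x)\,S\,F(y)$. The two are {\bf bireducible} if each reduces to the other.

Put $\Omega:=\T^\N$. Let $\Sys(\Gamma)$ be the compact space of shift-invariant probability measures on $\Omega^\Gamma$. Let $\Erg(\Gamma)$ be the Borel subset of ergodic systems and $\Mix(\Gamma)$ that of free mixing systems. If $Z$ is a standard Borel $\Gamma$-space, a Borel injection $Z\to\Omega$ induces an equivariant Borel injection $Z\to\Omega^\Gamma$. Hence every $\Gamma$-system occurs in $\Sys(\Gamma)$, and a Borel family of invariant probability measures on a fixed $Z$ is a Borel family in $\Sys(\Gamma)$.

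Isomorphism is an analytic relation, since it asserts the existence of a joining under which the two coordinate $\sigma$-algebras agree. The choice of model is immaterial for our results. Indeed, after identifying $\Omega^\Gamma$ with $[0,1]$ as a Borel space, distribution functions transport all non-atomic systems to Lebesgue measure in a Borel way.

\subsection{Poisson suspensions}

Let $\Gamma$ be infinite, with left regular representation $\lambda$ on $\ell^2(\Gamma)$. The {\bf singular part} $\calH^\sing$ of a unitary representation on $\calH$ is the common kernel of all bounded intertwining operators $\calH\to\ell^2(\Gamma)$. It is a closed invariant subspace, is respected by unitary equivalences and direct sums, and is zero for subrepresentations of multiples of $\lambda$.

Let $\bfE=(E,m)$ be a $\sigma$-finite system. Its {\bf Poisson suspension} $\bfP(\bfE)$ is the $\Gamma$-system given by the Poisson point process $N$ on $E$ with intensity $m$. We use the standard facts from \cite[Chapters 4, 12 and 18]{LP}. There is an equivariant decomposition into symmetric tensor powers,
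\begin{equation}\label{e.fock}
 \Ltwo(\bfP(\bfE))\cong\C\oplus\bigoplus_{k\ge1}\Ltwo(E)^{\odot k}.
\end{equation}
The summand $k=1$ consists of the compensated integrals $I(f)=\int f\,d(N-m)$, and for real $f\in\Ltwo(E)$ one has
\begin{equation}\label{e.levy}
 \mathbb{E}\,\mathrm{e}^{\mathrm{i}I(f)}=\exp\int(\mathrm{e}^{\mathrm{i}f}-1-\mathrm{i}f)\,dm .
\end{equation}

We call $\bfE$ {\bf admissible} if $m$ is non-atomic and the following hold.
\begin{enumerate}
\item[(A1)] The diagonal action on $E\times E$ has a fundamental domain, i.e., a Borel set whose translates are disjoint and cover almost everything.
\item[(A2)] There are countably many Borel functions in $\Ltwo(E)^\sing$ whose translates separate the points of $E$ and have no common zero.
\end{enumerate}

\begin{lemma}\label{l.poisson}
The Poisson suspension of an admissible system is free and mixing. Two admissible systems are isomorphic if and only if their suspensions are.
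\end{lemma}

\begin{proof}
By (A1), the action on $E^k$ has a fundamental domain for each $k\ge2$, so $\Ltwo(E)^{\otimes k}$ is a multiple of $\lambda$. In particular $\langle\pi(\gamma)f,g\rangle^2\to0$ as $\gamma\to\infty$ for $f,g\in\Ltwo(E)$, and mixing follows from \eqref{e.fock}.

Also by (A1), $m$ is infinite and each $\gamma\ne1$ moves almost every point. The graph of $\gamma$ is $m\otimes m$-null. So almost surely the Poisson configuration is nonempty and contains no pair $e,\gamma e$. Thus the suspension is free.

Isomorphic systems clearly have isomorphic suspensions. Conversely, let $U$ be the unitary operator induced by an isomorphism of $\bfP(\bfE)$ and $\bfP(\bfE')$. By the first paragraph, the singular part of the orthogonal complement of the constants in \eqref{e.fock} is $I(\Ltwo(E)^\sing)$. Hence there is a unitary intertwiner
\[ W:\Ltwo(E)^\sing\to\Ltwo(E')^\sing\quad\text{with}\quad UI(f)=I'(Wf). \]
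For $f_1,\dots,f_d\in\Ltwo(E)^\sing$, the random vectors $(I(f_k))_k$ and $(I'(Wf_k))_k$ therefore have the same law. By \eqref{e.levy} and uniqueness of the L\'evy measure, the images of $m$ under $(f_k)_k$ and of $m'$ under $(Wf_k)_k$ agree on $\C^d\setminus\{0\}$.

Choose a sequence $(f_k)$ in $\Ltwo(E)^\sing$ such that both $(f_k)$ and $(Wf_k)$ contain a family as in (A2). The maps
\[ e\mapsto\bigl(f_k(\gamma^{-1}e)\bigr)_{\gamma,k},\qquad
   e'\mapsto\bigl((Wf_k)(\gamma^{-1}e')\bigr)_{\gamma,k} \]
are equivariant Borel injections of $E$ and $E'$ into $\C^{\Gamma\times\N}\setminus\{0\}$. On the set where a given coordinate has modulus greater than $1/n$, the two image measures are finite and agree on cylinders, hence coincide. These countably many sets cover the complement of $0$. So the image measures are equal, and $\bfE\cong\bfE'$.
\end{proof}

\section{Systems with quasi-discrete spectrum of order two}\label{s.qds}

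Let $\N^{<\N}$ be the set of finite sequences of natural numbers. We write $|s|$ for the length of $s$ and, if $s\neq\emptyset$, $s^-$ for $s$ without its last entry. Let $V$ and $W$ be the $\Q$-vector spaces with bases $(e_s)_{s\in\N^{<\N}}$ and $(f_n)_{n\ge0}$. Define a linear map by
\[ q:V\to W,\qquad qe_s:=f_{|s|}, \]
and fix a linear right inverse $j$ of $q$. Put
\[ U:=V\oplus W,\qquad\Lambda(v,w):=(0,qv), \]
and fix a monomorphism $\iota$ of the countable $\Q$-vector space $\ker\Lambda$ into $\T$. Then $\bfX_U$ is a QDS-system of order two. Its factors are parametrized by the closed set $\calL\subseteq\{0,1\}^U$ of $\Lambda$-invariant subgroups.

We first observe that the comparison of two such factors is an extension problem.

\begin{lemma}\label{l.ext}
Let $M,M'$ be subgroups of $V$ with
\[ q(M)=q(M')=:A,\qquad M\cap\ker q=M'\cap\ker q=:B. \]
Then $H:=M\oplus A$ and $H':=M'\oplus A$ belong to $\calL$, and the following assertions are equivalent:
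\begin{enumerate}[\upshape (i)]
\item The signatures $H$ and $H'$ are isomorphic.
\item There is a morphism of signatures $H\to H'$.
\item There is a homomorphism $\sigma:M\to M'$ with $\sigma|_B=\id$ and $q\sigma=q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Invariance and (i)$\Rightarrow$(ii) are clear. In both groups the kernel of $\Lambda$ is $B\oplus A$. Since $\iota$ is injective, a morphism $\alpha:H\to H'$ is the identity there. Let $\sigma(v)$ be the first component of $\alpha(v,0)$. Then $\sigma|_B=\id$ and
\[ (0,q\sigma(v))=\Lambda\alpha(v,0)=\alpha(0,qv)=(0,qv), \]
which gives (iii). A map as in (iii) is bijective by the five lemma, and then $\sigma\oplus\id$ is an isomorphism of signatures.
\end{proof}

A {\bf tree} is a nonempty subset of $\N^{<\N}$ closed under taking initial segments. The trees with an infinite branch form a complete analytic set \cite[27.1]{Kec}. This remains true among the trees having nodes of every length, since one may join any tree, at a new root, to a fixed tree that has nodes of every length but no infinite branch. We consider only such trees.

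Fix pairwise distinct primes $p_n$ $(n\ge0)$ and $r_n$ $(n\ge1)$. For a tree $\calT$ let $M_\calT\le V$ be the group generated by the elements
\[ p_{|s|}^{-k}\,e_s\quad(s\in\calT),\qquad
   r_{|s|}^{-k}\,(e_s+e_{s^-})\quad(\emptyset\ne s\in\calT),\qquad k\ge0 . \]
The group $A:=q(M_\calT)$ is generated by all $p_n^{-k}f_n$ and $r_n^{-k}(f_n+f_{n-1})$, so it does not depend on $\calT$. Marking subspaces by divisibility is a classical device in Abelian group theory; compare \cite{DM,Rig} for related completeness results.

\begin{lemma}\label{l.tree}
The homomorphism $q:M_\calT\to A$ has a homomorphic right inverse if and only if $\calT$ has an infinite branch.
\end{lemma}

\begin{proof}
If $(s_n)_{n\ge0}$ is a branch, the linear map $f_n\mapsto e_{s_n}$ sends $A$ into $M_\calT$ and is a right inverse.

For the converse, let $\Z_{(p)}$ be the ring of rationals with denominator prime to $p$, so that $\bigcap_kp^k\Z_{(p)}=\{0\}$. If $|s|\ne n$, the $e_s$-coordinate of each element of $M_\calT$ lies in $\Z_{(p_n)}$. Hence
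\[ \textstyle\bigcap_kp_n^kM_\calT\subseteq\operatorname{span}\{e_s:|s|=n\}. \]
The basis $\{e_s+e_{s^-}:|s|=n\}\cup\{e_s:|s|\ne n\}$ generates the same lattice as the original one. Using it, we find in the same way that
\[ \textstyle\bigcap_kr_n^kM_\calT\subseteq\operatorname{span}\{e_s+e_{s^-}:|s|=n\}. \]
Now let $\sigma$ be a right inverse. The first inclusion shows that $\sigma(f_n)=\sum_{|s|=n}d_se_s$, a finite sum supported in $\calT$. The second, applied to $\sigma(f_n+f_{n-1})$, yields
\[ d_t=\sum_{s^-=t}d_s\qquad(|t|=n-1). \]
So each node with nonzero coefficient has a successor with nonzero coefficient. Since $d_\emptyset=1$, there is an infinite branch.
\end{proof}

\begin{thm}[Anti-classification]\label{t.qds}
Each of the following conditions defines a complete analytic set of pairs $(H,H')\in\calL\times\calL$:
\begin{enumerate}[\upshape a)]
\item $\bfX_H$ and $\bfX_{H'}$ are isomorphic.
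\item $\bfX_H$ and $\bfX_{H'}$ are topologically conjugate.
\item $\bfX_H$ is isomorphic to a factor of $\bfX_{H'}$.
\end{enumerate}
Moreover, $H\mapsto\bfX_H$ can be realized as a continuous map $\calL\to\Erg(\Z)$.
\end{thm}

\begin{proof}
By Theorem \ref{t.abramov}, each condition asserts the existence of an isomorphism or a morphism of signatures, so the three sets are analytic. For a tree $\calT$ put
\[ B_\calT:=M_\calT\cap\ker q,\qquad H_\calT:=(B_\calT+jA)\oplus A,\qquad H'_\calT:=M_\calT\oplus A . \]
For fixed $v$, the condition $v\in M_\calT$ is open in $\calT$. Moreover, $v\in B_\calT+jA$ if and only if $qv\in A$ and $v-jqv\in M_\calT$. Hence $\calT\mapsto(H_\calT,H'_\calT)$ is Borel.

For this pair, condition (iii) of Lemma \ref{l.ext} says precisely that $q:M_\calT\to A$ has a right inverse. By Lemma \ref{l.tree}, each of a)--c) therefore holds if and only if $\calT$ has an infinite branch. This proves completeness.

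Finally, identify $\Omega$ with $\T^U$. The factor $\bfX_H$ of $\bfX_U$ is generated by the map $U^*\to\Omega$ whose $u$-th coordinate is $\chi(u)$ for $u\in H$ and $1$ otherwise. This map is jointly continuous in $\chi$ and $H$, so the law of the associated stationary process is continuous in $H$.
\end{proof}

In particular, isomorphism on $\Erg(\Z)$ is complete analytic, which is the theorem of \cite{FRW}.

\begin{rem}
Two factors of $\bfX_U$ with discrete spectrum are isomorphic only if they are equal. The difficulty also disappears for signatures of order two with $\ker\Lambda$ free Abelian, the class considered in \cite[Thm.~6.7]{HM}. There $\Lambda(H)\le\ker\Lambda$ is free as well, so $\Lambda:H\to\Lambda(H)$ splits, and the signature is determined by the two subgroups $\iota(\Lambda(H))\le\iota(\ker\Lambda)$ of $\T$.
\end{rem}

\section{Infinite systems with a prescribed fibre}\label{s.inf}

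This section does not use Section \ref{s.qds}. We fix an infinite group $\Gamma$ and an amenable group $G$. To each ergodic $G$-system $\bfX$ we shall attach an admissible $\Gamma$-system $\bfE(\bfX)$ from which $\bfX$ can be recovered.

\subsection*{An estimate in the group algebra}

We identify $g\in\Gamma$ with $\lambda(g)$, and work in the group von Neumann algebra with its trace $\tau(a)=\langle a\delta_1,\delta_1\rangle$. Put
\[ \|a\|_1:=\tau\bigl((aa^*)^{1/2}\bigr),\qquad\|a\|_2:=\tau(aa^*)^{1/2}. \]
Recall that $\|ab\|_1\le\|a\|_1\|b\|$ and $\|ga\|_1=\|a\|_1$. For $F\subseteq\Gamma$, a family $(c_i)$ in $\Gamma$ is {\bf $F$-separated} if $c_ic_{i'}^{-1}\notin F$ whenever $i\ne i'$. Since $\Gamma$ is infinite, there are arbitrarily large $F$-separated families for each finite $F$.

\begin{lemma}\label{l.small}
For every $\varepsilon>0$ there is a finite set $J\neq\emptyset$ with the following property. For all finite sets $T$ and $F\subseteq\Gamma$ there is an $F$-separated family $c:T\times C_4\times J\to\Gamma$ such that
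\[ \Bigl\|\sum_{w\in C_4,\,j\in J}w\,c(t,w,j)\Bigr\|_1\le\varepsilon|J|^{1/2}\qquad(t\in T). \]
\end{lemma}

\begin{proof}
We may assume that $1\in F=F^{-1}$. Starting from $a_0=1$, we construct elements
\[ a_{k+1}=a_k\,\frac{1+\omega g}{\sqrt2}\qquad(\omega\in C_4,\ g\in\Gamma\text{ depending on }k). \]
If $C$ is the support of $a_k$, we shall take $g\notin C^{-1}FC$. Then inductively $a_k$ is supported on an $F$-separated set of $2^k$ elements and has coefficients in $2^{-k/2}C_4$. In particular $\|a_k\|_2=1$.

To describe one step, write
\[ a=a_k,\qquad M=aa^*,\qquad R=(1+M)^{-1},\qquad b=a^*R^2a, \]
and put $u_k:=\tau(MR)=1-\tau(R)>0$. Since $\tau(M)=1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e.cs}
 u_k^2\le\tau(MR^2)=\tau(b),\qquad\|a_k\|_1^2\le\tau(MR)\,\tau(1+M)=2u_k .
\end{equation}

\smallskip\noindent
\emph{Choice of $g$.} Take $g_1,\dots,g_N$ with $g_i^{-1}g_l\notin C^{-1}FC$ for $i\ne l$. Then
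\[ \tau(b)^2\le\Bigl\|\frac1N\sum_ig_ibg_i^{-1}\Bigr\|_2^2
 =\frac{\|b\|_2^2}{N}+\frac1{N^2}\sum_{i\ne l}\tau(g_ibg_i^{-1}g_lbg_l^{-1}). \]
For large $N$, some $g=g_i^{-1}g_l$ with $i\ne l$ therefore satisfies $\tau(bgbg^{-1})\ge\tau(b)^2/2$.

\smallskip\noindent
\emph{Choice of $\omega$.} For $\omega\in C_4$ put $Z=(\omega g+\bar\omega g^{-1})/2$ and $d=aZa^*$. The next value of $M$ is $M+d$; let $R'=(1+M+d)^{-1}$. Applying the resolvent identity twice gives
\[ R'=R-RdR+RdR'dR . \]
Since $\|Z\|\le1$, we have $0\le M+d\le2M$, whence $R'\ge R/2\ge R^2/2$. It follows that
\[ \tau(R')\ge\tau(R)-\tau(RdR)+\tfrac12\tau(ZbZb). \]
Averaged over $\omega\in C_4$, the term $\tau(RdR)$ vanishes and $\tau(ZbZb)$ becomes $\frac12\tau(bgbg^{-1})$. So for some $\omega$ we have $\tau(R')\ge\tau(R)+\tau(b)^2/8$. By \eqref{e.cs}, this choice gives
\[ u_{k+1}\le u_k-u_k^4/8 . \]

\smallskip\noindent
\emph{Conclusion.} As $u_0=1/2$, we obtain $ku_k^4\le4$, and \eqref{e.cs} yields $\|a_k\|_1\le2k^{-1/8}$. Fix $k$ with $8k^{-1/8}\le\varepsilon$, and let $J:=\{1,\dots,2^k\}$. This set depends only on $\varepsilon$. Write $|J|^{1/2}a_k=\sum_{j\in J}\omega_jc_j$, with support $C$. Choose a $C^{-1}FC$-separated family $(g_{t,v})_{t\in T,v\in C_4}$ and put
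\[ c(t,w,j):=c_j\,g_{t,\,w\bar\omega_j}. \]
This family is $F$-separated, and
\[ \sum_{w,j}w\,c(t,w,j)=|J|^{1/2}a_k\sum_{v\in C_4}v\,g_{t,v}. \]
The last sum has operator norm at most $4$, and the claim follows.
\end{proof}

\subsection*{The construction}

Let $\Gamma_n\uparrow\Gamma$ and $G_n\uparrow G$ be finite symmetric sets containing $1$. By amenability we can choose, successively, finite nonempty sets $\Phi_n\subseteq G$ with
\begin{equation}\label{e.folner}
 |g\Phi_n\,\triangle\,\Phi_n|\le|\Phi_n|/n\qquad(g\in G_n\Phi_1\cdots\Phi_{n-1}).
\end{equation}
The elements of $T_n:=\Phi_n\times\{1,\dots,2^n\}$ are called {\bf types}. We define finite sets $J_n$ and $I_n:=T_n\times C_4\times J_n$ recursively: put
\[ N_n:=|I_1|\cdots|I_{n-1}|\,|T_n|\,|T_{n+1}|,\qquad\varepsilon_n:=(nN_n)^{-2}, \]
and let $J_n$ be the set given by Lemma \ref{l.small} for $\varepsilon_n$. Let $K:=\prod_{n\ge1}I_n$, with the product of the uniform measures. The coordinates of $x\in K$ are written $x_n=(t_n,w_n,j_n)$, and $h_n\in\Phi_n$ is the first component of $t_n$.

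Next we choose maps $c_{n,t}:I_n\to\Gamma$ for $n\ge1$ and $t\in T_{n+1}$. We use the notation
\begin{align*}
 \Pi_n(x)&:=c_{1,t_2}(x_1)\,c_{2,t_3}(x_2)\cdots c_{n,t_{n+1}}(x_n),\qquad\Pi_0:=1,\\
 Q_n&:=\Gamma_n\,\Pi_{n-1}(K),\\
 \Delta_{n,t}&:=Q_n\,\{c_{n,t}(i)\,c_{n,t}(i')^{-1}:i\ne i'\}\,Q_n^{-1}.
\end{align*}
Run through the pairs $(n,t)$ one at a time, in order of increasing $n$. When $(n,t)$ is reached, the finite set $Q_n$ is already known. Let $D$ be the union of $\{1\}$ and all earlier sets $\Delta_{n',t'}$, and take $c_{n,t}$ from Lemma \ref{l.small} with $T=T_n$ and $F=Q_n^{-1}DQ_n$. In this way we achieve that
\begin{equation}\label{e.disjoint}
 \text{the sets $\Delta_{n,t}$ are pairwise disjoint and do not contain $1$,}
\end{equation}
and that
\begin{equation}\label{e.small}
 \Bigl\|\sum_{w,j}w\,c_{n,t}(s,w,j)\Bigr\|_1\le\varepsilon_n|J_n|^{1/2}\qquad(s\in T_n,\ t\in T_{n+1}).
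\end{equation}

Write $x\sim_nx'$ if $x_k=x'_k$ for all $k>n$, and $x\sim x'$ if this holds for some $n$. The least such $n$ is the {\bf level} of the pair. Put $L_n(x):=h_1\cdots h_n$. For $x\sim_nx'$ define
\begin{align*}
 \alpha(x',x)&:=\Pi_n(x')\,\Pi_n(x)^{-1}\in\Gamma,\\
 \beta(x',x)&:=L_n(x')\,L_n(x)^{-1}\in G,\\
 \rho(x',x)&:=\textstyle\prod_{k\le n}w'_k\bar w_k\in C_4 .
\end{align*}
These expressions do not change when $n$ is increased, and they define cocycles of $\sim$. The point of the construction is that a value of $\alpha$ reveals the type just above its level.

\begin{lemma}\label{l.type}
Let $x\sim x'$ have level $n\ge1$. Then $\alpha(x',x)\ne1$. If $\tilde x\sim\tilde x'$ and
\[ \alpha(\tilde x',\tilde x)=g^{-1}\alpha(x',x)\,g\quad\text{for some }g\in\Gamma_n, \]
then $t_{n+1}(\tilde x)=t_{n+1}(x)$.
\end{lemma}

\begin{proof}
With $t=t_{n+1}(x)=t_{n+1}(x')$ we have
\[ \alpha(x',x)=\Pi_{n-1}(x')\,c_{n,t}(x'_n)\,c_{n,t}(x_n)^{-1}\,\Pi_{n-1}(x)^{-1}. \]
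Hence $g^{-1}\alpha(x',x)g\in\Delta_{n,t}$ for all $g\in\Gamma_n$, and this element is not $1$. So the second pair has some level $k\ge1$, and the same element lies in $\Delta_{k,t_{k+1}(\tilde x)}$. Now use \eqref{e.disjoint}.
\end{proof}

Let $\bfX=(X,\mu)$ be an ergodic $G$-system, and let $Y:=K\times C_4\times X$ carry the product probability measure. We lift $\sim_n$ and $\sim$ to $Y$ by
\[ (x,z,\xi)\sim\bigl(x',\,\rho(x',x)z,\,\beta(x',x)\xi\bigr)\qquad(x\sim x'). \]
The lifted relations preserve the measure. Functions and cocycles on $K$ will also be regarded as defined on $Y$.

Let $E$ be the quotient of $\Gamma\times Y$ by the relation
\[ (\gamma,y)\approx(\gamma\,\alpha(y,y'),\,y')\qquad(y\sim y'). \]
By Lemma \ref{l.type}, a class meets each layer $\{\gamma\}\times Y$ at most once. Enumerating $\Gamma$ and choosing from each class the point in the earliest layer, we identify $E$ with a Borel subset of $\Gamma\times Y$. Let $m$ be the restriction to $E$ of the product of counting measure and the measure of $Y$. Since $\approx$ preserves this product measure, $m$ does not depend on the transversal. Hence it is invariant under the action of $\Gamma$ by left multiplication, and we obtain a non-atomic $\sigma$-finite system $\bfE(\bfX):=(E,m)$.

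We identify $Y$ with the image of $\{1\}\times Y$. Then $E=\Gamma Y$, and for $y,y'\in Y$,
\begin{equation}\label{e.return}
 \gamma y=y'\iff y\sim y'\ \text{ and }\ \gamma=\alpha(y',y).
\end{equation}
In particular, the action on $E$ is free.

\subsection*{Admissibility}

\begin{thm}\label{t.adm}
The system $\bfE(\bfX)$ is admissible.
\end{thm}

\begin{proof}
(A1). Every orbit in $E\times E$ meets one of the sets $Y\times gY$, $g\in\Gamma$. Fix $g$, and suppose that $\gamma\ne1$ maps $(y,g\tilde y)\in Y\times gY$ back into this set. By \eqref{e.return},
\[ \gamma=\alpha(y',y),\qquad g^{-1}\gamma g=\alpha(\tilde y',\tilde y) \]
for some $y'\sim y$ and $\tilde y'\sim\tilde y$. Let $n$ be the level of $(y,y')$. By Lemma \ref{l.type}, either $g\notin\Gamma_n$ or $t_{n+1}(y)=t_{n+1}(\tilde y)$. Since $\sum_n|T_n|^{-1}<\infty$, the Borel--Cantelli lemma leaves only finitely many $n$ for almost every $(y,\tilde y)$, and hence only finitely many $\gamma$.

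So almost every orbit meets each set $Y\times gY$ in finitely many points. From such an orbit select the least point, in some Borel linear order, of the first set $Y\times gY$ that it meets. As the action is free, the selected points form a fundamental domain.

\smallskip

(A2). Consider the functions which vanish outside $Y$ and on $Y$ have the form
\[ f(x,z,\xi)=\car_C(x)\,z\,\car_S(\xi). \]
Here $C\subseteq K$ is a cylinder, possibly $K$ itself, and $S$ runs through a countable family of Borel sets which contains $X$ and separates its points. The translates of these functions separate the points of $E$ and have no common zero. It remains to show that $Vf=0$ for every intertwiner $V:\Ltwo(E)\to\ell^2(\Gamma)$ with $\|V\|\le1$.

Let $n$ be so large that $C$ depends only on $x_1,\dots,x_{n-1}$. Let $p$ run through the $N_n$ possible values of $(x_1,\dots,x_{n-1},t_n,t_{n+1})$, and let $i=(w,j)$ run through the values of $(w_n,j_n)$. This partitions $Y$ into sets $Y_{p,i}$, and we put $f_{p,i}:=f\car_{Y_{p,i}}$. On $Y_{p,i}$ the function $\Pi_n$ has a constant value $\gamma_{p,i}$. Since $\Pi_{n-1}$ depends only on $p$, \eqref{e.small} shows that
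\[ b_p:=\sum_{i=(w,j)}w\,\gamma_{p,i}\quad\text{satisfies}\quad\|b_p\|_1\le\varepsilon_n|J_n|^{1/2}. \]

Changing $i$ to $i'=(w',j')$ changes no type, so the corresponding value of $\beta$ is $1$. By \eqref{e.return}, the element $\gamma_{p,i'}\gamma_{p,i}^{-1}$ thus maps $Y_{p,i}$ onto $Y_{p,i'}$, multiplying $z$ by $w'\bar w$ and fixing $\xi$. Consequently
\[ \pi(\gamma_{p,i'}\gamma_{p,i}^{-1})f_{p,i}=w\,\overline{w'}\,f_{p,i'}, \]
which means that $v_p:=\bar w\,\pi(\gamma_{p,i})^{-1}f_{p,i}$ does not depend on $i$. We have $\|v_p\|^2\le m(Y_{p,i})\le|J_n|^{-1}$, and
\[ Vf=\sum_{p,i}w\,V\pi(\gamma_{p,i})v_p=\sum_pb_p\,Vv_p . \]

Let $P_p$ be the spectral projection of $b_pb_p^*$ for the interval $[0,\varepsilon_n|J_n|]$. Then $\|P_pb_p\|\le(\varepsilon_n|J_n|)^{1/2}$, and $\tau(1-P_p)\le\varepsilon_n^{1/2}$ by Markov's inequality. For the projection $P^{(n)}:=\bigwedge_pP_p$ we obtain
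\[ \|P^{(n)}Vf\|\le N_n\varepsilon_n^{1/2}=\frac1n,\qquad
   \tau(1-P^{(n)})\le N_n\varepsilon_n^{1/2}=\frac1n . \]
Since $\|(1-P^{(n)})\delta_\gamma\|^2=\tau(1-P^{(n)})$ for all $\gamma\in\Gamma$, the projections $P^{(n)}$ converge strongly to the identity. Hence $Vf=0$.
\end{proof}

\subsection*{Recovering the fibre}

That amenable groups are the ranges of ergodic cocycles is well known \cite{GS}. We verify the instance we need.

\begin{lemma}\label{l.ergodic}
Let $\tilde G:=C_4\times G$ and $\theta:=(\rho,\beta)$. A bounded measurable function $F$ on $K\times\tilde G$ with $F(x',\theta(x',x)g)=F(x,g)$ for $x\sim x'$ is almost everywhere constant.
\end{lemma}

\begin{proof}
The variables $\ell_n:=(w_n,h_n)$ are independent, and $\ell_n$ is uniform on $\tilde\Phi_n:=C_4\times\Phi_n$. By hypothesis, $F(x,\ell_1\cdots\ell_ng)$ does not depend on $x_1,\dots,x_n$. Let $F_n(g)$ be its integral over $K$. Then
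\[ \mathbb{E}\bigl(F(\cdot,g)\mid x_1,\dots,x_n\bigr)=F_n\bigl((\ell_1\cdots\ell_n)^{-1}g\bigr),\qquad
   F_{n-1}(g)=\frac1{|\tilde\Phi_n|}\sum_{\ell\in\tilde\Phi_n}F_n(\ell^{-1}g). \]
If the $G$-component of $g$ lies in $G_n$, the second formula and \eqref{e.folner} give
\[ \bigl|F_{n-1}\bigl((\ell_1\cdots\ell_{n-1})^{-1}g\bigr)-F_{n-1}(1)\bigr|\le\|F\|_\infty/n . \]
By martingale convergence, $F(x,g)=\lim_nF_n(1)$ for all $g$ and almost all $x$.
\end{proof}

We write $\xi(y)$ for the $X$-coordinate of $y\in Y$.

\begin{lemma}\label{l.descent}
Let $A\subseteq Y$ have positive measure, let $Z$ be a standard Borel $G$-space, and let $u:A\to Z$ be measurable with
\[ u(y')=\beta(y',y)\,u(y)\qquad(y,y'\in A,\ y\sim y'). \]
Then there is a measurable map $\varphi:X\to Z$, equivariant almost everywhere, such that $u=\varphi\circ\xi$ almost everywhere on $A$.
\end{lemma}

\begin{proof}
Suppose first that $A$ is conull. For almost every $\xi\in X$, the map
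\[ K\times\tilde G\to Z,\qquad(x,z,h)\mapsto h^{-1}u(x,z,h\xi) \]
has the invariance property of Lemma \ref{l.ergodic}, up to a null set. So it has an almost sure value $\varphi(\xi)$, which is measurable in $\xi$ by Fubini's theorem. Taking $h=1$ gives $u=\varphi\circ\xi$, and general $h$ then gives $h^{-1}\varphi(h\xi)=\varphi(\xi)$.

Apply this to the indicator function of a $\sim$-invariant set, with trivial action on $Z=\{0,1\}$. Since $\bfX$ is ergodic, it follows that $\sim$ is ergodic on $Y$. So in the general case the saturation of $A$ is conull. We extend $u$ to it by $u(y'):=\beta(y',y)u(y)$ for $y\in A$ with $y\sim y'$, and are back in the first case.
\end{proof}

\begin{thm}[Isomorphism]\label{t.recover}
Two ergodic $G$-systems $\bfX$ and $\bfX'$ are isomorphic if and only if $\bfE(\bfX)$ and $\bfE(\bfX')$ are isomorphic.
\end{thm}

\begin{proof}
The data $K,\alpha,\beta,\rho$ do not depend on the fibre, so one implication is clear. Conversely, let $\Psi:\bfE(\bfX)\to\bfE(\bfX')$ be an isomorphism. There are $g\in\Gamma$ and $A\subseteq Y$ of positive measure with $\Psi(A)\subseteq gY'$. Then $\psi:=g^{-1}\Psi$ is a measure-preserving bijection of $A$ onto a set $A'\subseteq Y'$. By \eqref{e.return}, both $\psi$ and $\psi^{-1}$ preserve $\sim$, and
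\begin{equation}\label{e.conj}
 \alpha(\psi y',\psi y)=g^{-1}\alpha(y',y)\,g\qquad(y,y'\in A,\ y\sim y').
\end{equation}

\smallskip\noindent
{\bf First step.} \emph{For almost every $y\in A$, we have $t_n(\psi y)=t_n(y)$ for all large $n$.}

Let $[y]_n$ be the $\sim_n$-class of $y$. The ratios $|A\cap[y]_n|/|[y]_n|$ are the conditional expectations of $\car_A$ on a decreasing sequence of $\sigma$-algebras. So they converge almost everywhere, and the limit is positive almost everywhere on $A$. As $|[y]_n|\ge2|[y]_{n-1}|$, it follows that
\[ |A\cap[y]_n|>|A\cap[y]_{n-1}| \]
for almost every $y\in A$ and all large $n$. For each such $n$ there is $y'\in A$ such that $(y,y')$ has level exactly $n$. Once $g\in\Gamma_n$, Lemma \ref{l.type} and \eqref{e.conj} give $t_{n+1}(\psi y)=t_{n+1}(y)$.

\smallskip\noindent
{\bf Second step.} \emph{Construction of equivariant maps.}

We discard the exceptional null set from $A$. Since $h_n$ is a component of $t_n$, the element
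\[ \kappa(y):=L_n(\psi y)\,L_n(y)^{-1}\in G \]
does not depend on $n$ for large $n$. From the definition of $\beta$ we get
\[ \beta(\psi y',\psi y)=\kappa(y')\,\beta(y',y)\,\kappa(y)^{-1}. \]
Hence Lemma \ref{l.descent} applies to the map $y\mapsto\kappa(y)^{-1}\xi(\psi y)$ on $A$, and also to the map $\psi y\mapsto\kappa(y)\xi(y)$ on $A'$. We obtain equivariant maps $\varphi:X\to X'$ and $\varphi':X'\to X$ with
\begin{equation}\label{e.phi}
 \xi(\psi y)=\kappa(y)\,\varphi(\xi(y)),\qquad\varphi'(\xi(\psi y))=\kappa(y)\,\xi(y)
\end{equation}
for almost every $y\in A$.

\smallskip\noindent
{\bf Third step.} \emph{The map $\varphi$ is an isomorphism.}

If $S\subseteq X'$ is $\mu'$-null, then so is $GS$. By \eqref{e.phi}, $\varphi(\xi(y))\notin GS$ for almost every $y\in A$, whence $\varphi_*\mu(S)<1$. So the ergodic probability measures $\varphi_*\mu$ and $\mu'$ are not mutually singular, and therefore they are equal.

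In particular, $\varphi'\circ\varphi$ is well defined and equivariant almost everywhere. By \eqref{e.phi} it is the identity on a set of positive measure, and by ergodicity it is the identity almost everywhere. Thus $\varphi$ is measure-preserving and essentially injective.
\end{proof}

\section{The isomorphism problem for an arbitrary group}\label{s.transfer}

We can now prove the main result. Let $\Sigma$ be the group of finitely supported permutations of $\N$. It is locally finite, hence amenable.

\begin{thm}[Transfer]\label{t.transfer}
Let $G$ be a countable amenable group and $\Gamma$ a countably infinite group. Then there is a Borel map $F:\Sys(G)\to\Mix(\Gamma)$ such that
\[ \bfX\cong\bfX'\iff F(\bfX)\cong F(\bfX'). \]
\end{thm}

\begin{proof}
We first reduce to the ergodic case. Given a $G$-system $(X,\mu)$, let $G\times\Sigma$ act on $(X^\N,\mu^{\otimes\N})$, the first factor diagonally and the second by permuting coordinates. By the Hewitt--Savage zero--one law, this system is ergodic. By the same law, the sets invariant under all permutations fixing $1$ are, modulo null sets, those depending only on the first coordinate. So the new system determines $\bfX$ up to isomorphism, and conversely. The map $\mu\mapsto\mu^{\otimes\N}$ is Borel and $G\times\Sigma$ is amenable. It therefore suffices to construct $F$ on $\Erg(G)$, for every amenable $G$.

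For $\bfX=(\Omega^G,\mu)\in\Erg(G)$ put
\[ F(\bfX):=\bfP(\bfE(\bfX)). \]
By Theorem \ref{t.adm} and Lemma \ref{l.poisson}, this system is free and mixing. By Theorem \ref{t.recover} and Lemma \ref{l.poisson},
\[ \bfX\cong\bfX'\iff\bfE(\bfX)\cong\bfE(\bfX')\iff F(\bfX)\cong F(\bfX'). \]

It remains to check that $F$ is Borel. The Borel $\Gamma$-space $E$ does not depend on $\mu$, and $m(S)$ is a Borel function of $\mu$ for each Borel set $S\subseteq E$. All the suspensions live on one standard Borel $\Gamma$-space, that of the counting measures on $E$ which are finite on every translate of $Y$. Let $S_1,\dots,S_d$ be disjoint Borel sets covered by finitely many such translates. The probability of prescribed values of $N(S_1),\dots,N(S_d)$ is a continuous function of $m(S_1),\dots,m(S_d)$. By a monotone class argument, the law of $N$ depends on $\mu$ in a Borel way. Section \ref{ss.spaces} now completes the proof.
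\end{proof}

\subsection*{Consequences}

\begin{cor}
For every countably infinite amenable group $\Gamma$, the isomorphism relations on $\Sys(\Gamma)$, $\Erg(\Gamma)$ and $\Mix(\Gamma)$ are all Borel bireducible with isomorphism of ergodic transformations.
\end{cor}

\begin{proof}
Theorem \ref{t.transfer} supplies the first and the last map in the chain of reductions
\[ \Erg(\Z)\to\Mix(\Gamma)\subseteq\Erg(\Gamma)\subseteq\Sys(\Gamma)\to\Erg(\Z).\qedhere \]
\end{proof}

\begin{cor}
For every countably infinite group $\Gamma$, the set of isomorphic pairs of free mixing $\Gamma$-systems is complete analytic. In particular, it is not Borel.
\end{cor}

\begin{proof}
Compose the map $\calL\to\Erg(\Z)$ of Theorem \ref{t.qds} with the map of Theorem \ref{t.transfer} for $G=\Z$.
\end{proof}

For the last consequence we use two deep results. By a theorem of Paolini and Shelah \cite{PS}, isomorphism of countable graphs is Borel reducible to isomorphism of countable torsion-free Abelian groups. By Hjorth's theorem \cite{Hj}, isomorphism of ergodic transformations is not Borel reducible to isomorphism of countable graphs.

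\begin{cor}
For every countably infinite group $\Gamma$, isomorphism of countable graphs is Borel reducible to isomorphism on $\Mix(\Gamma)$, but not conversely.
\end{cor}

\begin{proof}
The negative statement follows from Hjorth's theorem and Theorem \ref{t.transfer}. For the positive one it suffices to reduce isomorphism of Abelian groups $A$ with underlying set $\N$ to isomorphism of $\Sigma$-systems. We use a quotient of a product space, of the kind employed by Popa \cite{Pop}.

Let $k_1,k_2,\dots$ be independent and Haar distributed in $A^*$, and let $\mathbf{D}_A$ be the $\Sigma$-system generated by the variables $d_{ij}:=k_ik_j^{-1}$. Since $A^*\subseteq\T^\N=\Omega$, the generator $d_{12}$ realizes $\mathbf{D}_A$ in $\Sys(\Sigma)$. Each Fourier coefficient of this measure is $1$ or $0$ according to whether certain finitely many equations hold in $A$. So $A\mapsto\mathbf{D}_A$ is Borel. Clearly, isomorphic groups give isomorphic systems.

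By the Hewitt--Savage law, a function of the $d_{ij}$ which is invariant under all permutations fixing $1$ and $2$ depends only on $(k_1,k_2)$. It is also invariant under simultaneous rotation of the $k_i$, so it depends only on $d_{12}$. An isomorphism $\mathbf{D}_A\cong\mathbf{D}_{A'}$ therefore yields a measure space isomorphism $\varphi:A^*\to(A')^*$ with $d'_{12}=\varphi(d_{12})$. By equivariance, $d'_{ij}=\varphi(d_{ij})$ for all $i\ne j$.

Now $d_{12}$ and $d_{23}$ are independent with product $d_{13}$, so $\varphi(ab)=\varphi(a)\varphi(b)$ for almost all $(a,b)$. A unimodular measurable function which is multiplicative almost everywhere agrees almost everywhere with a character. Hence composition with $\varphi$ and with $\varphi^{-1}$ gives mutually inverse homomorphisms between $A'$ and $A$.
\end{proof}

\begin{rem}
Amenability of $G$ enters only through \eqref{e.folner} and Lemma \ref{l.ergodic}. Theorem \ref{t.transfer} shows that the amenable groups have the simplest isomorphism problem among all countably infinite groups. We do not know whether the problem for a non-Abelian free group is strictly harder.
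\end{rem}

\end{document}
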